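\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb,booktabs}
\usepackage[letterpaper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newenvironment{proof}{\par\noindent\emph{Proof:} }{\hfill$\Box$\par\medbreak}
\newcommand{\tab}{\hspace{.25in}}
\newcommand{\nxt}{\mathit{next}}
\newcommand{\prv}{\mathit{prev}}

\begin{document}

\title{A Polynomial-Time Approximation Scheme for the\\ Traveling Repairman Problem on a Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A deterministic polynomial-time approximation scheme is given for the traveling repairman problem on a line. A repairman of bounded speed earns the profit of each request whose location he visits during its time window. Windows and profits are arbitrary, and neither the windows nor the speed are relaxed. The problem is strongly NP-hard, and the best previous polynomial-time ratio, dating from 2003, was $O(\log n)$. The scheme rests on a decomposition theorem for graphs drawn on two pages, whose loss does not grow with the depth of the decomposition. For unit-length windows and equal profits, where a ratio of 3 was known and NP-hardness was open, an optimal run is found in $O(n^4)$ time.
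\end{abstract}

\section{Introduction}

Time windows make a routing problem hard to take apart. A request with a long window can be served in many different parts of a route, and an algorithm that optimizes those parts separately may count it many times. The usual remedy is to keep only requests of one scale, which costs a logarithmic factor. This factor has remained even when all requests lie along a single road. We show that in this case almost nothing needs to be lost.

In the \emph{traveling repairman problem} on a line, there are $n$ \emph{service requests}. Request $j$ has a location $x_j$, a \emph{time window} $[r_j,d_j]$, and a nonnegative \emph{profit}, all rational and written in binary. A \emph{service run} is a function $f$ from times to locations with $|f(t)-f(t')|\le|t-t'|$. It serves request $j$ if $f(t)=x_j$ for some $t\in[r_j,d_j]$. Service takes no time, and each request pays at most once. We seek a run of maximum profit and write OPT for that profit. The problem is also called orienteering, or prize-collecting TSP, with time windows.

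Our main result is that, for every fixed $\epsilon>0$, a run of profit at least $(1-\epsilon)\mathrm{OPT}$ can be found in polynomial time. Tsitsiklis \cite{Tsitsiklis} proved that deciding whether all requests on a line can be served is strongly NP-complete, so no fully polynomial scheme exists unless P${}={}$NP. The exponent of our running time is doubly exponential in a polynomial of $1/\epsilon$, and the scheme is not meant to be practical.

Bar-Yehuda, Even, and Shahar \cite{BES} gave an $O(\log n)$-approximation for this problem, and a $(4+\epsilon)$-approximation for unit-length windows. To our knowledge, no constant ratio has been published for arbitrary windows; see \cite{Survey} for a survey. Gao, Jia, Mitchell, and Zhao \cite{Gao} match the optimal profit on a line by enlarging every window by an $\epsilon$ fraction of its length, in time quasi-polynomial in $n$ and the longest window length. For general metrics, the known ratios are $O(\log^2 n)$ \cite{Bansal}, a logarithmic ratio when window lengths are polynomially related \cite{CKP}, and a logarithmic ratio in quasi-polynomial time \cite{CP}.

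Frederickson and Wittman \cite{FW} improved the ratio for unit-length windows to 3, on any tree. They proved that case NP-hard on trees and noted that no hardness proof was known on a line. Our second result settles this question: with unit-length windows and equal profits, the problem on a line can be solved exactly in polynomial time.

Our scheme starts from a planar picture of double counting. List the stops of a run in order, and join consecutive stops at the same location by a \emph{chord}. Between the ends of a chord, the repairman stays on one side of that location. Chords belonging to the same side do not cross. To credit a request only to the first stop that serves it, an algorithm needs to handle both ends of one chord together. We therefore want to split the list recursively into sets, each made of a constant number of intervals, while separating the ends of few chords.

Planar separators \cite{LT} make each split cheap. Applied directly, however, they lose a fraction of the profit at each of logarithmically many levels. This is the obstacle that makes the scheme of Adamaszek and Wiese \cite{AW} for packing rectangles quasi-polynomial. We avoid it in two steps. We expose the chords in a greedy order, so that the total cost of cutting unexposed chords is small. We also delete a small random set of chords in advance, after which separators can be routed around all remaining exposed chords.

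Several ingredients are borrowed. The diagonal coordinates come from \cite{BES}, the shifting argument from \cite{Baker}, and the outline of the dynamic program from \cite{AW}. Merging intervals while keeping degrees bounded is an idea of Guillemot and Marx \cite{GM} that underlies twin-width \cite{Twin}. Our deletion rule, which adds forced choices to a random sample, is in the spirit of quasi-uniform sampling \cite{Varadarajan}. Following orbits of interval pairings, with periodic pairings treated separately, is familiar from \cite{AHT}.

In Sect.~\ref{sec:times}, we reduce the possible service times to a polynomial number. In Sect.~\ref{sec:expose}, we state the decomposition theorem and choose the order in which chords are exposed. In Sect.~\ref{sec:thin}, we choose the chords to delete, and in Sect.~\ref{sec:split}, we finish the proof of the theorem. In Sect.~\ref{sec:line}, we give the approximation scheme. In Sect.~\ref{sec:unit}, we give the exact algorithm for unit-length windows.

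\section{Restricting the Service Times}
\label{sec:times}

A \emph{site} is the location of a request, and a \emph{stop} is a pair $(t,y)$ of a time and a site. A \emph{schedule} is a sequence of stops with $t_{i+1}-t_i\ge|y_{i+1}-y_i|$. In the coordinates
\[ u=t+y,\qquad v=t-y, \]
this condition says that neither $u$ nor $v$ decreases. A schedule serves request $j$ if it has a stop at $x_j$ during $[r_j,d_j]$. It is \emph{gapless} if no site lies strictly between the sites of two consecutive stops.

For an integer $h\ge2$, let $T_h$ be the set of times obtained by adding at most $4h$ differences $x_i-x_j$ to an endpoint of a window. This set has size $n^{O(h)}$.

\begin{lemma}\label{lem:times}
Some gapless schedule with at most $n^2$ stops, all at times in $T_h$, has profit at least $(1-1/h)\mathrm{OPT}$.
\end{lemma}

\begin{proof}
For each request served by an optimal run, choose one \emph{event} $(t,y)$ at which it is served, and list the events in order of time. Call the numbers $r_j+x_j$ and $d_j+x_j$ the $u$-\emph{marks}, and call $r_j-x_j$ and $d_j-x_j$ the $v$-\emph{marks}. A $u$-\emph{strip} is a single $u$-mark or a maximal open interval containing none. Define $v$-strips likewise.

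For an event $(t,y)$, let $\hat u$ and $\hat v$ be the largest marks of each kind that do not exceed its coordinates. They exist because its request has been released. Its \emph{floor time} is $\max\{\hat u-y,\hat v+y\}$. This is at most $t$, and it is a window endpoint plus one difference.

Divide the list into groups by repeatedly removing the longest prefix that lies in one $u$-strip or in one $v$-strip. Number the groups and discard the least profitable residue class modulo $h$. In each remaining group, choose as \emph{keys} the first event, the last, a leftmost, and a rightmost. Schedule the keys in their original order, each as early as its floor time and the speed allow. No key becomes later. Leave each key at once at full speed, add a stop at every site passed, and wait at the next key if necessary. The result is gapless and has at most $n^2$ stops.

Let $e'$ be the first event of a discarded group and $e$ the first event of the next group. They lie in different $u$-strips and different $v$-strips. Hence the marks $\hat u,\hat v$ of $e$ are at least the coordinates of $e'$, and therefore at least those of every earlier key. It follows that $e$ is scheduled at its floor time, as is the first key overall. So the time of each key is a floor time plus fewer than $4(h-1)$ distances between sites, and every stop has its time in $T_h$.

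Finally, consider a remaining group that lies in a $v$-strip; the other case is symmetric. Its events share one value $\hat v$. Every stop from its first key to its last has a $v$-coordinate between $\hat v$ and the original $v$-coordinate of its last event. For a request $j$ of the group, the mark $r_j-x_j$ is at most $\hat v$, and the mark $d_j-x_j$ is at least every value in the strip. One of these stops is at $x_j$, and that stop serves $j$.
\end{proof}

\section{Exposing Chords}
\label{sec:expose}

A \emph{chord diagram} on $[N]=\{1,\dots,N\}$ is a set of disjoint pairs of points, called \emph{chords}. Each chord has a nonnegative weight and lies on one of two \emph{pages}. Chords $\{a,b\}$ and $\{a',b'\}$ on the same page never satisfy $a<a'<b<b'$. Thus the chords and the path $1,2,\dots,N$ together form a planar graph. Let $W$ be the total weight of the chords.

A $q$-\emph{decomposition} is a rooted tree of nonempty subsets of $[N]$ with the following properties. The root is $[N]$. Each internal node is partitioned by its two or three children. Each node is a union of at most $q$ intervals of integers, and each leaf has at most $q$ points. A chord is \emph{intact} if its ends lie in the same leaf.

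\begin{theorem}\label{thm:intact}
{\bf (Intact Chords Theorem)}
For every $\epsilon>0$ there is a computable integer $q$ such that every chord diagram has a $q$-decomposition whose intact chords have weight at least $(1-\epsilon)W$.
\end{theorem}

The proof takes this section and the next two. The constructions in it are used only for analysis.

A \emph{cut} is one of the half-integers $3/2,\dots,N-1/2$. A set of cuts divides the real interval $(1/2,N+1/2)$ into open intervals called \emph{blocks}. A chord is \emph{exposed} if its ends lie in different blocks, and those blocks are then \emph{neighbors}. We insert the cuts one at a time, and call the situation after $s$ insertions \emph{stage} $s$.

\begin{lemma}\label{lem:stages}
There are an order of insertion and numbers $\nu_1\ge\dots\ge\nu_{N-1}\ge0$, with sum at most $2W$, such that:
\begin{enumerate}
\item[(a)] at every stage, each block has at most 24 neighbors;
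\item[(b)] at stage $s\ge1$, the unexposed chords passing over any one half-integer have weight at most $\nu_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
First order the cuts greedily as $c_1,\dots,c_{N-1}$. Choose $c_i$ to maximize the weight $\mu_i$ of the chords that pass over it and over none of $c_1,\dots,c_{i-1}$. The $\mu_i$ do not increase, and their sum is $W$.

We construct the stages backward from stage $N-1$, ensuring that stage $s$ includes $c_1,\dots,c_{\lfloor s/2\rfloor}$. Then (b) holds with $\nu_s=\mu_{\lfloor s/2\rfloor+1}$.

At stage $N-1$, each block has at most one neighbor. At stage $s$, the neighbor graph is simple and planar, so its degrees sum to less than $6(s+1)$. Give each cut a cost equal to the sum of the degrees of the two blocks beside it. The costs total less than $12(s+1)$. At least $(s+1)/2$ cuts are not required at stage $s-1$, so one of them costs less than 24. Remove it. The merged block has fewer than 24 neighbors, and no other degree increases.
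\end{proof}

\section{Thinning the Ladders}
\label{sec:thin}

Fix the stages of Lemma~\ref{lem:stages}, assume $\epsilon<1$, and set
\[ m=\lceil12/\epsilon\rceil,\qquad k=(m+1)^{m^2}. \]
A quantity is \emph{bounded} if it is at most a computable function of $m$ alone.

At a given stage, a \emph{ladder} is the set of all chords on one page that join two given distinct blocks, provided this set is nonempty. Its chords $\{a_i,b_i\}$ are nested:
\[ a_1<\dots<a_\ell<b_\ell<\dots<b_1. \]
The real intervals $[a_1,a_\ell]$ and $[b_\ell,b_1]$, labeled with the page, are its \emph{ports}. We pair the two ports by the decreasing bijection that matches $a_i$ with $b_i$ and is linear in between.

Distinct ports on one page are disjoint. Indeed, an exposed chord of that page with an end in $(a_i,a_{i+1})$ would have its other end in $(b_{i+1},b_i)$, and so would belong to the ladder. Each block contains at most 24 ports of each page.

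A \emph{step} moves from a real point in a port to the point paired with it. A \emph{walk} is a sequence of consecutive steps on alternating pages. A starting point and a first page determine a unique maximal walk, which may be infinite. The reverse of a finite walk is also a walk.

A ladder is \emph{new} at stage $t$ if it joins the two blocks created at that stage. Every ladder at a later stage consists of consecutive chords of exactly one new ladder, its \emph{origin}. Its ports lie in those of the origin, and the pairings agree. A step inherits the origin of its ladder, and its \emph{birth} is the stage at which that origin was new. The following observation will be used repeatedly.

\begin{quote}
$(*)$\quad If every step of a walk at stage $s$ has birth at most $t$, where $t\le s$, then it is also a walk at stage $t$, with the same origins.
\end{quote}

Let $P$ be a port of a ladder that is new at stage $t$. For $z\in P$, follow the maximal stage-$t$ walk that starts from $z$ on the page of $P$. The \emph{itinerary} of $z$ is the list of stage-$t$ ports from which its first $2k$ steps start; the list is shorter if the walk ends sooner. The \emph{cells} of $P$ are its maximal intervals of constant itinerary. Each step carries an interval monotonically into one block, where the ports of the next page divide it into at most 49 intervals. So $P$ has at most $49^{2k}$ cells. A step at any stage is \emph{from} the cell of its origin that contains its starting point.

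A cell $J$ is \emph{periodic} if its itinerary has length $2k$ and has least period $p\le k$. Since pages alternate, $p$ is even. Taking $p$ steps at stage $t$ therefore defines a continuous, strictly increasing map $g_J$ on $J$.

\begin{lemma}\label{lem:return}
Suppose steps $0$ and $i$ of a walk are from the same cell $J$, where $0<i\le k$, and no step between them has a later birth. Then $J$ is periodic, its period $p$ divides $i$, and steps $0,p,2p,\dots,i$ are all from $J$.
\end{lemma}

\begin{proof}
By $(*)$, we may work at the stage at which $J$ was defined. Let $z_0,z_1,\dots$ be the points of the walk. Both $z_0$ and $z_i$ have the itinerary $w$ of $J$. If $w$ had length less than $2k$, the itinerary of $z_i$ would be shorter than that of $z_0$. Thus $w$ has length $2k$ and period $i$, and $J$ is periodic.

A word with periods $p$ and $i$ and length at least $p+i$ has period $\gcd(p,i)$ \cite{FineWilf}. Hence $p$ divides $i$. The points whose itineraries begin with the first $p$ letters of $w$ form an interval, on which the $p$-step map is increasing. This interval contains $z_0,z_p,\dots,z_{i-p}$. So the sequence $z_0,z_p,\dots,z_i$ is monotone. Its first and last terms lie in $J$, and therefore all its terms do.
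\end{proof}

A \emph{spiral} in a walk is a set of $m+1$ steps from one cell, with no step of later birth between the first and the last.

\begin{lemma}\label{lem:rank}
A walk of $k$ steps contains a spiral or has steps from more than $m^2$ cells.
\end{lemma}

\begin{proof}
We show by induction on $c$ that a walk with no spiral and with steps from at most $c$ cells has at most $(m+1)^c-1$ steps. This is clear for $c=0$. Otherwise, choose a cell of latest birth. At most $m$ steps are from it. Removing them leaves at most $m+1$ walks, each using at most $c-1$ cells. The number of steps is thus at most $m+(m+1)((m+1)^{c-1}-1)=(m+1)^c-1$.
\end{proof}

To interrupt spirals, we number their turns. For each periodic cell $J$, extend $g_J$ to an increasing homeomorphism $g$ of the real line. In each component $U$ of $\{z:g(z)\ne z\}$, fix a point $z_U$. For an integer $a$, \emph{turn} $a$ of $U$ is the interval from $g^a(z_U)$, included, to $g^{a+1}(z_U)$, excluded. The turns partition $U$, and $g$ carries each turn to the next. An interval that is disjoint from its image under $g$ contains no fixed point. It also meets at most two turns, since otherwise it would contain both ends of a turn.

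We now \emph{cancel} some points in each port $P$ of each new ladder. Let $t$ be the stage at which the ladder is new.
\begin{description}
\item[Rule 1.] Select every cell independently with probability $1/m$, and cancel its points.
\item[Rule 2.] Cancel $z\in P$ if the stage-$t$ walk from $z$ on the page of $P$ has at least $k$ steps, and its first $k$ steps are from more than $m^2$ cells, none of them selected. Call such a point \emph{forced}.
\item[Rule 3.] For each periodic cell, choose a uniformly random residue modulo $m$. Cancel the points of the cell whose turn numbers have that residue.
\end{description}
Cancellation is relative to the port $P$. A step is \emph{blocked} if either of its ends is cancelled in the corresponding port of its origin. A chord is \emph{deleted} if the step along it is blocked, and otherwise it \emph{survives}.

\begin{lemma}\label{lem:loss}
The random choices can be fixed so that the deleted chords have weight at most $\epsilon W/2$. The forced points of each port form a bounded number of intervals.
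\end{lemma}

\begin{proof}
Walks and cells do not depend on the random choices. A point is therefore forced with probability at most $(1-1/m)^{m^2}\le1/m$. Each other rule also cancels it with probability at most $1/m$. So a chord is deleted with probability at most $6/m\le\epsilon/2$.

Whether a point is forced depends only on the cells of its first $k$ steps. Each block contains a bounded number of ports, and each of these meets a bounded number of cells of its origin. Thus each of the $k$ steps subdivides an interval of starting points into a bounded number of intervals.
\end{proof}

We fix such choices for the rest of the proof.

\section{Separating the Diagram}
\label{sec:split}

We first show that a suitable interval can be enlarged to a simple set that no surviving exposed chord leaves. Fix a stage $s$. Its \emph{breakpoints} are the ends of its blocks and ports and, within each port, the ends of the cells and forced intervals of the origin. Each block has a bounded number of breakpoints. Ends of turns are not counted as breakpoints, since there may be too many of them.

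An interval is \emph{clear} if it is a single point, or if no walk of $0$ to $2k$ steps starting in it reaches a breakpoint. For either first page, all points of a clear interval behave alike for $2k$ steps. Their walks use the same ladders, and at both ends of each step they agree on the cell and on being forced.

\begin{lemma}\label{lem:closure}
Every clear interval $I$ lies in a set $I^+$ such that each surviving exposed chord with one end in $I^+$ has both ends there. Moreover, $I^+$ is a union of a bounded number of intervals, each the image of a subinterval of $I$ under at most $2k$ steps.
\end{lemma}

\begin{proof}
From each point of $I$, start a walk on each page. Stop the walk when it returns to $I$, or when its next step is blocked or does not exist. Let $I^+$ be the set of points visited, including $I$ itself.

Consider a surviving exposed chord with an end $z\in I^+$. If $z\in I$, the chord is the first step of one of our walks. Otherwise it is either the step by which a walk reached $z$ or the next step of that walk, according to its page. The step is not blocked, so in every case the other end lies in $I^+$.

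For the second claim, fix the first page. It suffices to divide $I$ into a bounded number of intervals, on each of which all walks stop after the same number of steps, at most $2k$. For each $i\le2k$, the starting points whose maximal walks are in $I$ after $i$ steps form an interval. We may therefore divide $I$ into a bounded number of intervals, on each of which the first return within $2k$ steps occurs at the same step or does not occur. Let $I_0$ be one of them. Follow it, ignoring blocked steps, until it returns, cannot continue, or has taken $2k$ steps. Write $I_i$ for its image after $i$ steps.

Suppose first that this process ends by a return or by being unable to continue. Such walks need no blocked step to end them. We amend the definition of $I^+$ by letting them run to that end, whether or not their steps are blocked. More generally, the argument of the second paragraph remains valid if any walk passes some blocked steps, as long as it finally stops for one of the three stated reasons. In the remaining case it is therefore enough to divide $I_0$ into at most two intervals, and to find for each a single step that is blocked for all its points. We stop the walks just before that step.

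In this remaining case, $I_0$ takes $2k$ steps without returning to $I$. Two images $I_a$ and $I_b$, with $b-a$ positive and even, are then disjoint. Otherwise, reversing $a$ steps would show that $I_{b-a}$ meets $I_0$.

Choose a step of latest birth $t$ among the $2k$ steps. Either in the walk or in its reverse, this step begins a subwalk of $k$ steps. By $(*)$, the subwalk is a walk at stage $t$. If it has steps from more than $m^2$ cells, then one of those cells is selected or its starting point is forced. Since $I$ is clear, the same step is then blocked for every point of $I_0$.

Otherwise, by Lemma~\ref{lem:rank}, the subwalk contains a spiral, from some cell $J$. Let $K$ be the image of $I_0$ at which the spiral starts, and let $g=g_J$. By Lemma~\ref{lem:return}, the intervals $K,g(K),\dots,g^m(K)$ all lie in $J$ and all start steps from $J$ in the subwalk. As $K$ and $g(K)$ are disjoint, $K$ has no fixed point and meets at most two turns. Divide it accordingly. For each piece, one of its images under $g^0,\dots,g^{m-1}$ lies in a turn cancelled by Rule 3. The step from that image is blocked for the whole piece.
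\end{proof}

A \emph{fragment} of a set $X\subseteq[N]$ is a maximal set of consecutive integers of $X$ lying in one block.

\begin{lemma}\label{lem:split}
There is a bounded number $c$ with the following property. If $X$ has exactly $q$ fragments at stage $s\ge1$, then $X$ can be partitioned into at most three sets, each with at most $2q/3+c\sqrt q$ fragments, such that the surviving chords joining different sets have weight at most $c\sqrt q\,\nu_s$.
\end{lemma}

\begin{proof}
The constants hidden in this proof are bounded. Replace each fragment $\{a,\dots,b\}$ by the real interval $(a-1/2,b+1/2)$, and call the ends of these intervals \emph{fragment ends}. Divide the intervals at every point from which a walk of at most $2k$ steps reaches a breakpoint or a fragment end. The division points and the open intervals between them are \emph{parts}. Every part is clear.

Only breakpoints of blocks within distance $2k$ of a block meeting $X$, in the neighbor graph, can cause a division. By Lemma~\ref{lem:stages}(a), there are $O(q)$ of these. Each breakpoint or fragment end can be reached from at most $4k+1$ points. So there are $O(q)$ parts.

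Form a graph on the parts that contain integers. Join two parts if a chord joins them, or if they contain consecutive integers of one fragment. This graph is a minor of the planar graph of the diagram. Give weight 1 to the first part of each fragment and weight 0 to the others.

The separator theorem \cite{LT} partitions any vertex-weighted planar graph on $M$ vertices into sets $A,B,S$, where no edge joins $A$ to $B$, each of $A$ and $B$ has at most two thirds of the weight, and $|S|\le\sqrt{8M}$. Apply it, and let $Z$ be the union of the sets $I^+$ for $I\in S$. For a suitable bounded $c$, we have $|S|\le c\sqrt q/2$, and $Z$ is a union of at most $c\sqrt q/2$ intervals. Each of these intervals is a point or contains no fragment end, so it meets at most one fragment.

Our three sets are $X\cap Z$, the integers of the parts in $A$ that lie outside $Z$, and those of the parts in $B$ that lie outside $Z$. The first set has at most $c\sqrt q/2$ fragments. Within a fragment of $X$, a maximal run of parts of $A$ starts at the first part or follows a part of $S$. There are thus at most $2q/3+|S|$ such runs, and removing $Z$ adds at most $c\sqrt q/2$ fragments. The same holds for $B$.

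A chord joining two of the three sets has exactly one end in $Z$. If it survives, it is unexposed, by Lemma~\ref{lem:closure}. It passes over a half-integer that separates an integer in $Z$ from an adjacent integer outside $Z$. There are at most $c\sqrt q$ such half-integers, and Lemma~\ref{lem:stages}(b) gives the bound.
\end{proof}

\par\noindent\emph{Proof of Theorem~\ref{thm:intact}:}
Let $q$ be a multiple of 4 with $q\ge(16c/\epsilon)^2$. Then $2q/3+c\sqrt q\le3q/4$. We go through the stages in order, maintaining a partition of $[N]$ that initially has one set. Each new cut increases the total number of fragments by at most one. Whenever a set reaches $q$ fragments, we replace it by the nonempty sets given by Lemma~\ref{lem:split}, which become its children. At the last stage every fragment is a single point, so each leaf has fewer than $q$ points. The resulting tree is a $q$-decomposition.

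Consider the sum, over the current sets, of the number of fragments in excess of $3q/4$. It starts at zero, grows by at most one per stage, and falls by $q/4$ at each replacement. Hence the $i$th replacement occurs no earlier than stage $iq/4$. As the $\nu_s$ do not increase, the surviving chords that are not intact have weight at most
\[
c\sqrt q\sum_i\nu_{iq/4}\ \le\ c\sqrt q\cdot\frac4q\sum_s\nu_s\ \le\ \frac{8cW}{\sqrt q}\ \le\ \frac{\epsilon W}{2}.
\]
By Lemma~\ref{lem:loss}, the deleted chords account for at most another $\epsilon W/2$.
\hfill$\Box$\medbreak

The counts above give $c=2^{O(k^2)}$, so $q$ is at most doubly exponential in a polynomial of $1/\epsilon$.

\section{Repairman Problem for a Line}
\label{sec:line}

Our algorithm uses dynamic programming to search over schedules and their decompositions together. Each subproblem is given a set of requests that it alone may count. The only difficulty is to describe these sets briefly.

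Let $h=\lceil2/\epsilon\rceil$, and let $q$ be the constant of Theorem~\ref{thm:intact} for $\epsilon/2$. Divide the sorted list of release times into at most $2q+2$ ranges, and the sorted list of sites into at most $4q+3$ ranges. Each pair of ranges determines a class of requests. A \emph{grid set} is a union of such classes, for some choice of ranges. There are $2^{O(q^2)}n^{O(q)}$ grid sets.

For a schedule of length $N$, a \emph{state} $(X,\beta,R)$ has three components. The set $X\subseteq[N]$ is a nonempty union of at most $q$ intervals. The map $\beta$ assigns a stop with time in $T_h$ to the first and last index of each maximal interval of $X$. The set $R$ is a grid set.

A \emph{solution} of the state assigns such a stop to every index in $X$, agrees with $\beta$, and obeys the speed limit between consecutive integers in $X$. Its value is the profit of the requests in $R$ that it serves.

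A \emph{split} of the state consists of two or three states whose index sets partition $X$ and whose grid sets are disjoint subsets of $R$. Their assigned stops must agree with $\beta$, and must obey the speed limit wherever consecutive integers lie in different index sets.

\begin{table}[!hbt]
\begin{tabular}{l}
\toprule
\textbf{REPAIRMAN-LINE}\\
\midrule
\tab For $N$ from $1$ to $2n^2$,\\
\tab\tab For each state $\sigma=(X,\beta,R)$, in order of increasing $|X|$,\\
\tab\tab\tab If $|X|\le q$, set $V[\sigma]$ to the best value of a solution, by enumeration.\\
\tab\tab\tab Otherwise, set $V[\sigma]$ to the largest sum of entries over the splits of $\sigma$.\\
\tab\tab\tab (Use $-\infty$ if there is no solution or no split.)\\
\tab Return the schedule for the largest entry found with $X=[N]$.\\
\bottomrule
\end{tabular}
\end{table}

For the analysis, take the schedule of Lemma~\ref{lem:times} and write each stop twice, so that stop $i$ has indices $2i-1$ and $2i$. Let $N\le2n^2$ be the new length. For a request $j$, let $\rho(j)$ be the first index whose time is at least $r_j$. Requests with no such index are not served, and we ignore them. Let $\nxt(j)$ be the first index at site $x_j$ that is at least $\rho(j)$, and let $\prv(j)$ be the last index at $x_j$ before $\rho(j)$. Either may fail to exist. If the schedule serves $j$, then the stop at $\nxt(j)$ serves it.

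A set $X\subseteq[N]$ \emph{owns} $j$ if $\nxt(j)$ exists and lies in $X$, and $\prv(j)$ lies in $X$ whenever it exists. The owned requests need not form a grid set, so we add some others. The maximal intervals of $X$ and of its complement partition $[N]$. Let $I_X(j)$ be the one containing $\rho(j)$. Define $R(X)$ to contain $j$ if either
\begin{enumerate}
\item[(i)] $I_X(j)$ has a stop at $x_j$ and $I_X(j)\subseteq X$, or
\item[(ii)] $I_X(j)$ has no stop at $x_j$ and $X$ owns $j$.
\end{enumerate}

\begin{lemma}\label{lem:regions}
The sets $R(X)$ have the following properties.
\begin{enumerate}
\item[(a)] If $X$ owns $j$, then $j\in R(X)$.
\item[(b)] If $Y\subseteq X$, then $R(Y)\subseteq R(X)$.
\item[(c)] If $X$ and $Y$ are disjoint, then so are $R(X)$ and $R(Y)$.
\item[(d)] If $X$ is a union of at most $q$ intervals, then $R(X)$ is a grid set.
\end{enumerate}
\end{lemma}

\begin{proof}
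(a) If $I_X(j)$ has a stop at $x_j$, then it contains $\nxt(j)$ or $\prv(j)$. It therefore lies in $X$, and (i) holds. Otherwise (ii) holds.

(b) Condition (i) for $Y$ implies (i) for $X$. If (ii) holds for $Y$, then $X$ owns $j$, and (a) applies.

(c) The sets cannot both contain $\rho(j)$, and they cannot both own $j$. If (i) holds for $X$, then $I_X(j)$ lies in the complement of $Y$, and hence in $I_Y(j)$. So (ii) fails for $Y$. The last case is symmetric.

(d) There are at most $2q+1$ intervals in the partition defined by $X$. Since $\rho(j)$ is monotone in $r_j$, at most $2q+2$ ranges of release times determine $I_X(j)$ or its absence. Since the schedule is gapless, an interval has a stop at $x_j$ exactly when $x_j$ lies between its extreme sites. Thus at most $4q+3$ ranges of sites determine which intervals have a stop at $x_j$.

This information decides (i). It also decides (ii). Indeed, if $I_X(j)$ has no stop at $x_j$, then $\nxt(j)$ lies in the first later interval that has one, and $\prv(j)$ lies in the last earlier such interval.
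\end{proof}

\begin{theorem}\label{thm:ptas}
For every fixed $\epsilon\in(0,1)$, in polynomial time REPAIRMAN-LINE finds a service run on a line with profit at least $(1-\epsilon)\mathrm{OPT}$.
\end{theorem}

\begin{proof}
There are $2^{O(q^2)}n^{O(qh)}$ states, and each split uses at most three of them. This gives the running time. Solutions of the states in a split combine into a solution of their parent. No request is counted twice, because their grid sets are disjoint. By induction, every finite entry of $V$ yields a solution of at least that value.

To find a large entry, we build a chord diagram from the doubled schedule. Whenever stop $i'$ is the next stop at the site of stop $i$, add the chord $\{2i,2i'-1\}$. As the schedule is gapless, the stops in between lie all to the left of this site or all to its right. Put the chord on the page for that side, or on either page if there are no such stops.

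The chords are disjoint pairs. If two chords on the left page crossed, each would have an end between the ends of the other. Each of their sites would then lie strictly to the left of the other, which is impossible. The right page is symmetric.

For a served request $j$ with a previous index, $\{\prv(j),\nxt(j)\}$ is a chord. Let the weight of a chord be the total profit of the served requests that correspond to it in this way. Then $W\le\mathrm{OPT}$.

Take the decomposition given by the Intact Chords Theorem. Associate with each node $X$ the state that has the stops of our schedule and the grid set $R(X)$. By Lemma~\ref{lem:regions}, the children of a node form a split. By induction, the entry of a node is at least the total value of our schedule in the leaves below it. (At a node with at most $q$ points, enumeration does at least as well.)

A served request is owned by the leaf containing $\nxt(j)$ unless its chord is not intact. If owned, it contributes to the value of that leaf. The entry at the root is therefore at least
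\[ (1-1/h)\mathrm{OPT}-\epsilon W/2\ \ge\ (1-\epsilon)\mathrm{OPT}. \]
\end{proof}

The theorem also holds when the repairman must start at $y_0$ at time $t_0$ and finish at $y_1$ by time $t_1$, provided that trip is possible. Intersect each window with $[\,t_0+|x_j-y_0|,\ t_1-|x_j-y_1|\,]$, and drop the requests whose windows become empty. Any run for the new instance can be joined to the start before its first service, and to the finish after its last.

\section{Repairman with Unit-Time Windows on a Line}
\label{sec:unit}

Call the windows \emph{agreeable} if the requests can be numbered so that $r_1\le\dots\le r_n$ and $d_1\le\dots\le d_n$. Windows of equal length are agreeable. For such windows there is a short exact algorithm that does not use the preceding sections.

For a run $f$, call request $j$ \emph{high} if $f(t)\ge x_j$ at some time in its window, and \emph{low} if $f(t)\le x_j$ at some such time. Every request is high or low, and by continuity it is both exactly when it is served. Let the \emph{score} of $f$ be the profit of the high requests plus the profit of the low requests. If $P$ is the total profit of all requests, then the profit of $f$ is its score minus $P$. It suffices to maximize the score.

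Request $j$ is high exactly when the run has a point $(u,v)$ with
\begin{equation}\label{eq:high}
u\ge v+2x_j,\qquad u\ge r_j+x_j,\qquad v\le d_j-x_j.
\end{equation}
Any point in the window with $f(t)\ge x_j$ satisfies these inequalities. Conversely, they imply $f(t)\ge x_j$. If $t<r_j$, they give $f(r_j)\ge f(t)-(r_j-t)\ge x_j$, and if $t>d_j$, they similarly give $f(d_j)\ge x_j$.

Order points coordinatewise in $(u,v)$. The least point that can be reached from $(u,v)$ and satisfies (\ref{eq:high}) is
\[ H_j(u,v)=(\max\{u,\ v+2x_j,\ r_j+x_j\},\ v), \]
and it exists exactly when $v\le d_j-x_j$. The corresponding point for making $j$ low is
\[ L_j(u,v)=(u,\ \max\{v,\ u-2x_j,\ r_j-x_j\}), \]
which exists exactly when $u\le d_j+x_j$.

Each map either leaves a point unchanged or moves it onto one of the at most $3n$ \emph{guide lines}
\[ u=r_j+x_j,\qquad v=r_j-x_j,\qquad u-v=2x_j. \]
The points of a guide line are totally ordered. Our table entry $A[i,j,p,\ell]$ holds the least point found on guide line $\ell$ with score $p$, after considering the first $i$ requests for being high and the first $j$ for being low. To \emph{record} a point under $(i,j,p)$ is to store it for its guide line, unless a smaller point is already there. Let $x_{\min}$ and $x_{\max}$ be the extreme sites, and let $p_j$ be the profit of request $j$.

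\begin{table}[!hbt]
\begin{tabular}{l}
\toprule
\textbf{HIGH-LOW}\\
\midrule
\tab Record the point at site $x_{\min}$ and time $r_1-(x_{\max}-x_{\min})$ under $(0,0,0)$.\\
\tab For each stored point $z=A[i,j,p,\ell]$, in order of increasing $i+j$,\\
\tab\tab If $i<n$, record $z$ under $(i+1,j,p)$,\\
\tab\tab\tab and record $H_{i+1}(z)$, if it exists, under $(i+1,j,p+p_{i+1})$.\\
\tab\tab If $j<n$, record $z$ under $(i,j+1,p)$,\\
\tab\tab\tab and record $L_{j+1}(z)$, if it exists, under $(i,j+1,p+p_{j+1})$.\\
\tab Return the run leading to an entry of largest score.\\
\bottomrule
\end{tabular}
\end{table}

\begin{theorem}\label{thm:unit}
For agreeable windows and positive integer profits of total $P$, in $O(n^3P)$ arithmetic operations HIGH-LOW finds an optimal service run on a line. In particular, unit-length windows with equal profits require $O(n^4)$ operations.
\end{theorem}

\begin{proof}
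There are $O(n^3P)$ entries, each with at most four transitions. The points leading to an entry are nondecreasing in both coordinates. Joining them, and standing still before the first and after the last, gives a run with at least the recorded score.

Now let $f$ be an optimal run. We may assume that it stays between $x_{\min}$ and $x_{\max}$, so every point of $f$ from time $r_1$ on can be reached from our starting point. Let $a_j$ be the earliest time at which $f$ attains its maximum over window $j$. We claim that $a_j\le a_{j+1}$. Otherwise both times lie in both windows, and $a_{j+1}$ is an earlier maximum for window $j$. The earliest minima are ordered in the same way.

Merge these two sequences by time, and follow the corresponding transitions of the algorithm. Apply $H_j$ or $L_j$ exactly when $f$ makes $j$ high or low, respectively. By induction, the table always holds a point with the accumulated score that is at most the current point of $f$. Indeed, the next point of $f$ is reachable from the stored point, each map returns the least reachable point that passes its test, and recording can only replace a point by a smaller one. So the algorithm attains the score of $f$.
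\end{proof}

\end{document}
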